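\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Rank-free bounds for the Erd{\H o}s--Ginzburg--Ziv constant]{On rank-free bounds for the \\ Erd{\H o}s--Ginzburg--Ziv constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite abelian group of exponent $n$. Its Erd{\H o}s--Ginzburg--Ziv constant $\mathsf s(G)$ is the least length which forces a sequence over $G$ to contain $n$ terms with sum zero. The general upper bounds for $\mathsf s(G)$ grow at least exponentially with the rank. We show that, for $p$-groups with a bounded number of distinct invariant factors, the rank can be replaced by $\mathsf D(G)/n$, where $\mathsf D(G)$ is the Davenport constant. More precisely, $\log(\mathsf s(G)/n)$ has the order of magnitude $\mathsf D(G)/n$, uniformly in the prime, the exponent and the rank. The same holds for all $p$-groups whose rank is bounded by a fixed power of $p$. The first result extends to groups whose exponent is a bounded multiple of a prime power.
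\end{abstract}

\maketitle

\bigskip
\section{Introduction and Main Results}
\bigskip

Let $G=C_{n_1}\oplus\ldots\oplus C_{n_r}$, where $r\ge1$ and $1<n_1\mid\ldots\mid n_r=n$. We are concerned with two invariants of $G$.
\begin{itemize}
\item The {\it Davenport constant} $\mathsf D(G)$ is the least $l\in\N$ such that, among any $l$ elements of $G$ (repetition allowed), some non-empty selection has sum zero.

\smallskip
\item The {\it Erd{\H o}s--Ginzburg--Ziv constant} $\mathsf s(G)$ is the least $l\in\N$ for which such a selection can always be made with exactly $n$ terms.
\end{itemize}
We refer to \cite{GG} for their history. The basic exact results are the following (see \cite{Ol} for the first statement, and \cite[Theorem 5.8.3]{GHK}, which rests on \cite{Re}, for the second).

\medskip
{\bf Theorem A.} {\it If $G$ is a $p$-group, then $\mathsf D(G)=1+\sum_{i=1}^r(n_i-1)$. If $r\le 2$, then the same formula holds, and $\mathsf s(G)=2\mathsf D(G)-1$.}

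\medskip
In higher rank, exact values of $\mathsf s(G)$ are available only for special families, such as those found by Fan, Gao and Zhong \cite{FGZ}. In general, even the order of magnitude of $\log(\mathsf s(G)/n)$ is a problem. The next theorem collects the estimates closest to our subject.

\medskip
{\bf Theorem B.} {\it Let $n\ge2$ and $r\ge1$.
\begin{itemize}
\smallskip
\item $\mathsf s(C_n^r)\ge 2^r(n-1)+1$ {\rm (Harborth \cite{Ha})}.

\smallskip
\item $\mathsf s(C_n^r)\le (cr\log r)^r n$ for $r\ge2$, with an absolute constant $c$ {\rm (Alon and Dubiner \cite{AD95})}.

\smallskip
\item $\mathsf s(C_p^r)\le 4^rp$ for all primes $p$ which are large in terms of $r$ {\rm (Zakharov \cite{Za})}.

\smallskip
\item If $p$ is odd and $G$ is a $p$-group of exponent $n$ with $\mathsf D(G)\le 2n-1$, then $\mathsf s(G)\le \mathsf D(G)+2n-2$ {\rm (Schmid and Zhuang \cite{SZh})}.
\end{itemize}}

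\medskip
For further work on the dependence of $\mathsf s(C_n^r)$ on $r$, see \cite{SZa, HZ}. The last item of Theorem B differs from the others in that the rank does not appear in it. To our knowledge, no bound of this kind has been published beyond the range $\mathsf D(G)<2n$. There one embeds $G$ in $C_n^r$, or applies the inductive method, and by Harborth's inequality the outcome is exponential in $r$. For example, if $G=C_2^{10n}\oplus C_n$ and $n$ is a power of $2$, then $\mathsf D(G)=11n$, but these arguments give a bound for $\mathsf s(G)$ which is exponential in $n$. We will see that $\mathsf s(G)$ is linear in $n$.

\smallskip
The parameter which takes the place of the rank is
\[
\kappa(G)=\frac{n_1+\ldots+n_r}{n}\,.
\]
We have $1\le\kappa(G)\le r$, and for $p$-groups Theorem A gives $\mathsf D(G)/n\le\kappa(G)\le2\mathsf D(G)/n$. Furthermore, let $J(G)$ be the number of distinct values among those $n_i$ which exceed $n/(4r)$. Thus $J(G)$ is at most the number of distinct invariant factors, and for a $p$-group it is also at most $\lceil\log_p(4r)\rceil$.

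Our main result reads as follows.

\medskip
\begin{thm}\label{main}
Let $p$ be a prime and $G$ a finite abelian $p$-group of exponent $n>1$. Then
\[
e^{\kappa(G)/16}\,n\ \le\ \mathsf s(G)\ \le\ e^{25J(G)\kappa(G)}\,n \,.
\]
The lower bound is valid for all non-trivial finite abelian groups.
\end{thm}

\medskip
Hence, on every class of $p$-groups on which $J$ is bounded, $\log(\mathsf s(G)/n)$ and $\mathsf D(G)/n$ have the same order of magnitude. On such a class, $\mathsf s(G)=O(n)$ if and only if $\mathsf D(G)=O(n)$. Since $\kappa(C_n^r)=r$, the interest of the theorem lies in groups whose invariant factors are of very different sizes. The upper bound also has a version for arbitrary groups.

\medskip
\begin{thm}\label{general}
Let $G$ be a finite abelian group of exponent $n=mq$, where $q>1$ is a power of a prime $p\nmid m$, and let $G_p$ be its $p$-Sylow subgroup. Then
\[
\mathsf s(G)\le e^{(25mJ(G_p)+4m^2)\kappa(G)}\,n \,.
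\]
\end{thm}

\medskip
Both theorems are proved in Section \ref{3}, where we also list some applications. We pass from $mG$ to $G$ by induction, for powers $m$ of $p$. If the terms indexed by a set $B$ satisfy $m\sigma(B)=0$, then $m$ copies of $B$ have sum zero, and the task is to replace these copies by distinct terms. Instead of treating a single set $B$, we carry along an $\F_p$-linear combination of such sets whose moments vanish to a high order. A dimension count allows us to carry out the replacement for the whole combination at once, and it consumes only a small part of this order.

The use of the group algebra goes back to Olson \cite{Ol}, and the role played by the number $2m-1$ is familiar from algebraic proofs of the Erd{\H o}s--Ginzburg--Ziv Theorem (see \cite{AD93}). The dimension count is in the spirit of Frankl and Wilson \cite{FW}. Linear relations modulo polynomials of low degree were used for this problem in \cite{Za}, and the lower bound adapts a random construction of Bitz, Griffith and He \cite{BGH}.

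\bigskip
\section{Preliminaries}\label{2}
\bigskip

For $a,b\in\Z$ we write $[a,b]$ for the set of integers between $a$ and $b$. A sequence over $G$ is a family $S=(g_x)_{x\in X}$ indexed by a finite set, and $|X|$ is its length. For $B\subset X$ and $z\in\Z^X$ we set
\[
\sigma(B)=\sum_{x\in B}g_x\,,\qquad \sigma(z)=\sum_{x\in X}z_xg_x\,,\qquad |z|=\sum_{x\in X}z_x\,,
\]
and $\mathbf 1_B$ is the indicator vector of $B$. To each $x\in X$ we attach an indeterminate $y_x$, and we write $y^z=\prod_x y_x^{z_x}$ and $y^B=\prod_{x\in B}y_x$.

Let $G$ be a $p$-group with a basis $(e_1,\ldots,e_r)$, where $e_i$ has order $n_i$. We denote the natural basis of the group algebra by $(T^g)_{g\in G}$, and we put $u_i=T^{e_i}-1$ and $v_x=y_x-1$. Then
\[
\F_p[G]=\F_p[u_1,\ldots,u_r]/(u_1^{n_1},\ldots,u_r^{n_r})\,,
\]
and the monomials $u^cv^b$ with $c_i<n_i$ form a basis of $\F_p[G][y]$. Given real numbers $\theta_1,\ldots,\theta_r>0$, we assign to $u^cv^b$ the {\it weight} $\sum_i\theta_ic_i+|b|$. The {\it order} $\ord(f)$ of $f\in\F_p[G][y]$ is the least weight of a monomial occurring in $f$, with $\ord(0)=\infty$. Clearly,
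\[
\ord(f_1f_2)\ge\ord(f_1)+\ord(f_2)\,.
\]
For $f\in\F_p[y]$, this is the order of vanishing at $(1,\ldots,1)$, and it does not depend on $G$ or on the $\theta_i$. Substituting $y_x=1$ never decreases the order.

We say that $\Phi\colon\Z^X\to\F_p$ has {\it degree at most $d$} if it is an $\F_p$-linear combination of functions $z\mapsto\prod_x\binom{z_x}{j_x}$ with $|j|\le d$. Every integer-valued polynomial of degree at most $d$ gives such a function. For $f=\sum_zf_zy^z$ with $f_z\in\F_p[G]$, we set $\Phi*f=\sum_z\Phi(z)f_zy^z$.

\medskip
\begin{lem}\label{order}
Let $G$ be a $p$-group as above and $f\in\F_p[G][y]$.
\begin{enumerate}
\item If $\Phi$ has degree at most $d$, then $\ord(\Phi*f)\ge\ord(f)-d$.

\smallskip
\item For every $g\in G$, the coefficient of $T^g$ in $f$ is a polynomial in $\F_p[y]$ of order at least $\ord(f)-\sum_i\theta_i(n_i-1)$.

\smallskip
\item For $j\ge0$ and $b\in\Z$, let $\delta_j(b)=(-1)^j\binom{b-1}{j}\in\F_p$. Then $\delta_j(0)=1$, and $\delta_j$ vanishes on $[1,j]$. If $m$ is a power of $p$, then $\delta_{m-1}$ is the indicator function of $m\Z$.
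\end{enumerate}
\end{lem}

\begin{proof}
1. If $\Phi(z)=\prod_x\binom{z_x}{j_x}$, then $\Phi*f=y^j\partial^{[j]}f$, where $\partial^{[j]}$ is the Hasse derivative. Since $\partial^{[j]}v^b=\prod_x\binom{b_x}{j_x}\,v^{b-j}$, the order drops by at most $|j|$.

\smallskip
2. Taking the coefficient of $T^g$ sends $u^cv^b$ to a scalar multiple of $v^b$, and $c_i\le n_i-1$ for all $i$.

\smallskip
3. The first statement is clear. If $m$ is a power of $p$ and $Y$ is an indeterminate, then $(1+Y)^m=1+Y^m$ over $\F_p$. Hence $\delta_{m-1}$ has period $m$.
\end{proof}

\medskip
Let $k\in\N$ and let $\tau$ be a real number. A {\it $(k,\tau)$-polynomial} for $S=(g_x)_{x\in X}$ is a polynomial
\[
f=\sum_{B\subset X}\varphi(B)y^B\in\F_p[y]\quad\text{with}\quad\varphi(\emptyset)=1\quad\text{and}\quad\ord(f)\ge\tau\,,
\]
such that $|B|=k$ and $\sigma(B)=0$ whenever $B\ne\emptyset$ and $\varphi(B)\neq0$. Let $\mathsf N(G,k,\tau)$ be the least $l\in\N$ such that every sequence over $G$ of length $l$ (and hence every longer one) has a $(k,\tau)$-polynomial, with $\mathsf N(G,k,\tau)=\infty$ if there is no such $l$.

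If $\tau>0$, then $f(1,\ldots,1)=0$, so $f\ne1$ and $S$ has a zero-sum subsequence of length $k$. Moreover, expanding $f$ at $(1,\ldots,1)$ gives elements $\gamma_E\in\F_p$, for $E\subset X$ with $|E|\ge\tau$, such that
\begin{equation}\label{expand}
f=\sum_E\gamma_E\prod_{x\in E}(1-y_x)\,,\qquad\text{that is,}\qquad\sum_{E\supset B}\gamma_E=(-1)^{|B|}\varphi(B)\,.
\end{equation}

\medskip
\begin{lem}\label{start}
Let $G$ and $H$ be finite abelian $p$-groups.
\begin{enumerate}
\item If $k$ is a power of $p$ (possibly $k=1$), then $\mathsf N(\{0\},k,k)\le2k-1$.

\smallskip
\item $\mathsf N\big(G\oplus H,k,\tau-(\mathsf D(H)-1)\big)\le\mathsf N(G,k,\tau)$ for all $k$ and $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $|X|=2k-1$ and $\Phi(z)=\delta_{k-1}(|z|)$. By Lemma \ref{order}, the polynomial $\Phi*\prod_{x\in X}(1-y_x)$ has order at least $k$. Its constant term is $1$, and it involves only sets of size $0$ or $k$.

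\smallskip
2. Let $(g_x+h_x)_{x\in X}$ be a sequence with $g_x\in G$ and $h_x\in H$, and let $f$ be a $(k,\tau)$-polynomial for $(g_x)_{x\in X}$. We work in $\F_p[H][y]$ with all $\theta_i=1$. Since $y_xT^{h_x}-1$ has order at least $1$, the substitution $y_x\mapsto y_xT^{h_x}$ turns $f$ into an element of order at least $\tau$. By Lemma \ref{order}.2 and Theorem A, its coefficient of $T^0$ is the required polynomial.
\end{proof}

\medskip
\begin{lem}\label{exchange}
Let $a,L,M\in\N$, and let $X$ be a set with $|X|=a(1+2ML)$. To each $a$-element set $A\subset X$ let there be assigned an element $w(A)$ of a vector space. Suppose that, for every $Z\subset X$ with $|Z|=(L+1)a$, the vectors $w(A)$ with $A\subset Z$ span a space of dimension at most $\frac12\binom{|Z|}{a}$.

Then there are pairwise disjoint sets $A,U_1,\ldots,U_M\subset X$ with $|A|=a$ such that, for every $i\in[1,M]$, the vector $w(A)$ is a linear combination of vectors $w(A')$ with $A'\subset A\cup U_i$ and $A'\ne A$.
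\end{lem}

\begin{proof}
Partition $X$ uniformly at random into a set $A$ of size $a$ and sets $U_1,\ldots,U_{2M}$ of size $La$. Given $Z=A\cup U_i$, the set $A$ is a uniformly distributed $a$-element subset of $Z$. Those members of the family $(w(A'))_{A'\subset Z}$ which are not spanned by the other members are linearly independent, so they make up at most half of the family. Therefore each $U_i$ has the required property with probability at least $1/2$, and for some partition at least $M$ of them have it.
\end{proof}

\smallskip
To verify the hypothesis of Lemma \ref{exchange}, we will use the inequality
\begin{equation}\label{binom}
\binom{(L+1)a}{a-j}\le L^{-j}\binom{(L+1)a}{a}\qquad\text{for all } j\ge0\,,
\end{equation}
which follows by comparing consecutive binomial coefficients.

For a multiple $k$ of $\exp(G)$, let $\mathsf s_k(G)$ be the least length which forces a zero-sum subsequence of length $k$.

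\medskip
\begin{lem}\label{lower}
Let $G=C_{n_1}\oplus\ldots\oplus C_{n_r}$ with $1<n_1\mid\ldots\mid n_r=n$.
\begin{enumerate}
\item If $n\mid k$ and $K=(n_1+\ldots+n_r)/k$, then $\mathsf s_k(G)>e^{K/8-1}k$.

\smallskip
\item $\mathsf s(G)\ge e^{\kappa(G)/16}n$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Choose $l=\lfloor e^{K/8-1}k\rfloor$ elements of $G$ with all coordinates independent, the $i$-th coordinate being $1$ with probability $n_i/(4k)$ and $0$ otherwise. If $k$ given terms have sum zero, then the number of ones in their $i$-th coordinates is $0$ or at least $x=n_i$. Since $x!\ge\sqrt{2\pi x}\,(x/e)^x$, this has probability at most
\[
e^{-x/4}+\frac{(x/4)^x}{x!}\le e^{-x/8}\Big(e^{-x/8}+\frac{(e^{9/8}/4)^x}{\sqrt{2\pi x}}\Big)<e^{-x/8}\,.
\]
Indeed, the bracket is decreasing in $x$ and smaller than $0.95$ at $x=2$. Thus the expected number of zero-sum subsequences of length $k$ is less than $1$, because $\binom lk\le(el/k)^k\le e^{Kk/8}$.

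\smallskip
2. For $\kappa(G)\ge16$ this follows from 1. The sequence consisting of $n-1$ zeros and $n_i-1$ copies of the $i$-th basis element, for all $i$, shows that $\mathsf s(G)\ge(1+\kappa(G)/2)n$. This suffices for $\kappa(G)\le16$.
\end{proof}

\bigskip
\section{Proofs of the main results and some applications}\label{3}
\bigskip

The following proposition is the inductive step.

\medskip
\begin{prop}\label{step}
Let $m>1$ and $d_1,\ldots,d_r\ge1$ be powers of $p$, where $r\ge1$, and let $G=C_{md_1}\oplus\ldots\oplus C_{md_r}$. Let $\lambda>0$, and set $t=\lambda^{-1}\sum_{i=1}^r\sqrt{d_i}$. Then, for all $k\in\N$ and $\tau>0$,
\[
\mathsf N\big(G,\,mk,\,m(\tau-3t)\big)\le16e^{\lambda}m\,\mathsf N(mG,k,\tau)\,.
\]
\end{prop}

\begin{proof}
We may suppose that $a=\mathsf N(mG,k,\tau)$ is finite. We set
\[
M=2m-1\,,\qquad L=\lceil3e^\lambda\rceil\le4e^\lambda\,,\qquad\theta_i=\frac1{\lambda\sqrt{d_i}}\quad\text{for } i\in[1,r]\,,
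\]
so that $\sum_i\theta_id_i=t$. Let $S=(g_x)_{x\in X}$ be a sequence over $G$ of length
\[
|X|=a(1+2ML)\le4mLa\le16e^\lambda ma\,.
\]
We construct an $(mk,m(\tau-3t))$-polynomial for $S$ with the help of two assertions.

\medskip
\begin{enumerate}
\item[{\bf A1.}\,] There are pairwise disjoint sets $A,U_1,\ldots,U_M\subset X$ with $|A|=a$ and, for every $i\in[1,M]$, an element
\[
R_i=\sum_{A'\subset A\cup U_i,\ |A'|=a}\rho_i(A')\,T^{\sigma(A')}y^{A'}\in\F_p[G][y]
\]
with all $\rho_i(A')\in\F_p$, $\rho_i(A)=1$ and $\ord(R_i)\ge a-t$.
\end{enumerate}

\smallskip
\noindent{\it Proof of \,{\bf A1}}.\, Let $w(A')$ be the class of $T^{\sigma(A')}y^{A'}$ modulo the elements of order at least $a-t$. It suffices to verify the hypothesis of Lemma \ref{exchange}. Let $Z\subset X$ with $|Z|=(L+1)a$. The vectors $w(A')$ with $A'\subset Z$ lie in the span of the classes of the monomials $u^c\prod_{x\in E}v_x$, where
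\[
E\subset Z\,,\qquad|E|=a-j\quad\text{and}\quad\sum_{i=1}^r\theta_ic_i<j-t\quad\text{for some } j\ge1\,.
\]
For $s>0$ we have $(1-e^{-s})^{-1}\le1+1/s\le e^{1/s}$. Hence, for fixed $j$, the number of possible exponents $c$ is at most
\[
\sum_{c_1,\ldots,c_r\ge0}e^{\lambda(j-t-\sum_i\theta_ic_i)}=e^{\lambda(j-t)}\prod_{i=1}^r\frac1{1-e^{-\lambda\theta_i}}\le e^{\lambda(j-t)}\prod_{i=1}^re^{\sqrt{d_i}}=e^{\lambda j}\,.
\]
By \eqref{binom}, the dimension in question is at most
\[
\binom{|Z|}a\sum_{j\ge1}\Big(\frac{e^\lambda}L\Big)^j\le\binom{|Z|}a\sum_{j\ge1}3^{-j}=\frac12\binom{|Z|}a\,,
\]
as required. \qed

\medskip
The sequence $(mg_x)_{x\in A}$ over $mG$ has length $a$, and so it has a $(k,\tau)$-polynomial $\sum_{B\subset A}\varphi(B)y^B$. For $z\in\Z^X$ we define $b=b(z)\in\Z^A$ by $b_x=M-z_x$.

\medskip
\begin{enumerate}
\item[{\bf A2.}\,] There is a function $\Phi\colon\Z^X\to\F_p$ of degree at most $Ma-m\tau$ such that, whenever $b(z)\in[0,M]^A$,
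\[
\Phi(z)=\begin{cases}(-1)^{|B|}\varphi(B)&\text{if } b(z)=m\mathbf 1_B\text{ with }B\subset A,\\0&\text{if $b(z)$ is not of this form.}\end{cases}
\]
\end{enumerate}

\smallskip
\noindent{\it Proof of \,{\bf A2}}.\, With the coefficients $\gamma_E$ of \eqref{expand}, we set
\[
\Phi(z)=\sum_{E\subset A,\ |E|\ge\tau}\gamma_E\prod_{x\in E}\delta_{m-1}(b_x)\prod_{x\in A\setminus E}\delta_M(b_x)\,.
\]
The summand belonging to $E$ has degree at most
\[
(m-1)|E|+M(a-|E|)=Ma-m|E|\le Ma-m\tau\,.
\]
The only multiples of $m$ in $[0,M]$ are $0$ and $m$. Thus, by Lemma \ref{order}.3, for $b\in[0,M]^A$ this summand equals $\gamma_E$ if $b=m\mathbf 1_B$ with $B\subset E$, and it vanishes otherwise. Now \eqref{expand} gives the assertion. \qed

\medskip
We consider the product $F=R_1\cdot\ldots\cdot R_M$, which has order at least $M(a-t)$. It is an $\F_p$-linear combination of elements $T^{\sigma(z)}y^z$, where $z=\mathbf 1_{A_1}+\ldots+\mathbf 1_{A_M}$ for $a$-element sets $A_i\subset A\cup U_i$. For such a vector $z$ we have $b=b(z)\in[0,M]^A$. Since the sets $U_i$ are pairwise disjoint, the restriction of $z$ to $X\setminus A$ is the indicator vector of a set $C$, and
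\begin{equation}\label{terms}
|C|=|b|\qquad\text{and}\qquad\sigma(z)=M\sigma(A)-\sigma(b)+\sigma(C)\,.
\end{equation}
In particular, $C=\emptyset$ only if $A_1=\ldots=A_M=A$, and this term of $F$ has coefficient $1$.

Let $f\in\F_p[y]$ be obtained from $\Phi*F$ by taking the coefficient of $T^{M\sigma(A)}$ and then substituting $y_x=1$ for all $x\in A$. It is a linear combination of squarefree monomials $y^C$, and its constant term is $\varphi(\emptyset)=1$. Suppose that $y^C$ occurs in $f$ with $C\neq\emptyset$. By {\bf A2} and \eqref{terms}, there is a non-empty set $B\subset A$ with $\varphi(B)\ne0$ such that
\[
|C|=m|B|=mk\qquad\text{and}\qquad\sigma(C)=m\sigma(B)=0\,.
\]
Finally, Lemma \ref{order} yields
\[
\ord(f)\ge M(a-t)-(Ma-m\tau)-\sum_{i=1}^r\theta_imd_i=m\tau-Mt-mt\ge m(\tau-3t)\,.
\]
Hence $f$ is an $(mk,m(\tau-3t))$-polynomial for $S$.
\end{proof}

\medskip
\begin{prop}\label{iterate}
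Let $G=C_{n_1}\oplus\ldots\oplus C_{n_r}$ be a non-trivial $p$-group whose invariant factors take exactly $J$ distinct values. Let $k\ge\exp(G)$ be a power of $p$, and set $K=(n_1+\ldots+n_r)/k$. Then
\[
\mathsf N(G,k,k/2)\le2k\,\big(16e^{21K}\big)^J\,.
\]
\end{prop}

\begin{proof}
Let $\ell_0>\ldots>\ell_{J-1}$ be the distinct values, and let $\ell_J=1$. We set $\lambda=21K$ and, for $j\in[0,J]$,
\[
G_j=\ell_jG\qquad\text{and}\qquad k_j=k/\ell_j\,.
\]
Then $G_0=\{0\}$, $G_J=G$ and $k_J=k$. With $\tau_0=k_0$, Lemma \ref{start}.1 gives $\mathsf N(G_0,k_0,\tau_0)\le2k_0$.

For $j\in[0,J-1]$ let $m_j=\ell_j/\ell_{j+1}$. Then $m_jG_{j+1}=G_j$, $m_jk_j=k_{j+1}$, and $G_{j+1}$ is the direct sum of cyclic groups of orders $m_j\,(n_i/\ell_j)$, taken over all $i$ with $n_i\ge\ell_j$. Accordingly we define
\[
t_j=\frac1\lambda\sum_{i\colon n_i\ge\ell_j}\sqrt{n_i/\ell_j}\qquad\text{and}\qquad\tau_{j+1}=m_j(\tau_j-3t_j)\,.
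\]
The ratios $\tau_j/k_j$ start at $1$ and decrease by $3t_j/k_j$ in the $j$-th step. Since the $\ell_j$ are distinct powers of $p$, the total decrease is
\[
\sum_{j=0}^{J-1}\frac{3t_j}{k_j}=\frac3{\lambda k}\sum_{i=1}^r\ \sum_{j<J\colon \ell_j\le n_i}\sqrt{n_i\ell_j}\le\frac3{\lambda k}\sum_{i=1}^r\frac{n_i}{1-2^{-1/2}}=\frac{2+\sqrt2}7<\frac12\,.
\]
Thus $\tau_j>k_j/2$ for all $j$. By Proposition \ref{step}, each step multiplies the bound for $\mathsf N(G_j,k_j,\tau_j)/k_j$ by at most $16e^\lambda$, and the assertion follows.
\end{proof}

\medskip
\begin{proof}[Proof of Theorem \ref{main}]
The lower bound is Lemma \ref{lower}.2. For the upper bound we set $J=J(G)$ and $\kappa=\kappa(G)$. We write $G=G'\oplus H$, where $G'$ collects the cyclic factors with $n_i>n/(4r)$. Then $\exp(G')=n$, $\kappa(G')\le\kappa$, and $\mathsf D(H)-1<n/4$ by Theorem A. We apply Proposition \ref{iterate} to $G'$ with $k=n$, and then Lemma \ref{start}.2. Since $2\cdot16^J\le e^{4J}$ and $\kappa\ge1$, we obtain
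\begin{equation}\label{strong}
\mathsf s(G)\le\mathsf N(G,n,n/4)\le2n\big(16e^{21\kappa}\big)^J\le e^{25J\kappa}n\,,
\end{equation}
which completes the proof.
\end{proof}

\medskip
\begin{proof}[Proof of Theorem \ref{general}]
We perform one more step of the same kind. This time $m$ is not a power of $p$, and we match the sums exactly. Write $G=G_p\oplus H$, so that $mH=\{0\}$, and set $\kappa=\kappa(G)$ and
\[
a=\mathsf N(G_p,q,q/4)\,,\qquad t=\Big\lceil\frac q{4m}\Big\rceil\,,\qquad L=\big\lceil4|G|^{1/t}\big\rceil\,.
\]
We have $\kappa(G_p)\le m\kappa$, and so \eqref{strong} gives $a\le e^{25mJ(G_p)\kappa}q$. Since $\log x\le x/e$, we have $\log|G|\le\kappa mq/e$ and hence $L\le5e^{3m^2\kappa/2}$. Therefore
\[
a(1+2mL)\le11\,ma\,e^{3m^2\kappa/2}\le e^{(25mJ(G_p)+4m^2)\kappa}n\,.
\]
It remains to find a zero-sum subsequence of length $n$ in a sequence $(g_x)_{x\in X}$ over $G$ of length $a(1+2mL)$.

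Let $V$ be the quotient of $\F_p[y]$ by the polynomials of order greater than $a-t$. For an $a$-element set $A'$, let $w(A')\in V^G$ have the class of $y^{A'}$ in the component $\sigma(A')$ and zero in all other components. If $|Z|=(L+1)a$, then by \eqref{binom} the vectors $w(A')$ with $A'\subset Z$ span a space of dimension at most
\[
|G|\binom{|Z|}a\sum_{j\ge t}L^{-j}\le\frac13\binom{|Z|}a\,.
\]
We apply Lemma \ref{exchange} with $M=m$ and keep the component $\sigma(A)$ of each of the resulting relations. This gives pairwise disjoint sets $A,U_1,\ldots,U_m$ and polynomials $R_1,\ldots,R_m\in\F_p[y]$ of order at least $a-t+1$. Each $R_i$ is a linear combination of monomials $y^{A'}$ with $A'\subset A\cup U_i$, $|A'|=a$ and $\sigma(A')=\sigma(A)$, in which $y^A$ has coefficient $1$.

Let $\sum_{B\subset A}\varphi(B)y^B$ be a $(q,q/4)$-polynomial for the projection of $(g_x)_{x\in A}$ to $G_p$, with coefficients $\gamma_E$ as in \eqref{expand}. With $b_x=m-z_x$ for $x\in A$, we set
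\[
\Phi(z)=\sum_{E\subset A,\ |E|\ge q/4}\gamma_E\prod_{x\in E}\delta_{m-1}(b_x)\prod_{x\in A\setminus E}\delta_m(b_x)\,.
\]
This function has degree at most $ma-q/4$. For $b\in[0,m]^A$ it vanishes unless $b=m\mathbf 1_B$ for some $B\subset A$. In that case it equals $(-1)^{m|B|}\varphi(B)$, because $\delta_{m-1}(m)=(-1)^{m-1}$.

Let $f$ be obtained from $\Phi*(R_1\cdot\ldots\cdot R_m)$ by substituting $y_x=1$ for all $x\in A$. Every monomial $y^z$ of the product satisfies $\sigma(z)=m\sigma(A)$, and \eqref{terms} holds with $M=m$. Thus $f$ has constant term $1$, and each of its other monomials has the form $y^C$ with $|C|=m|B|$ and $\sigma(C)=m\sigma(B)$, where $B\ne\emptyset$ and $\varphi(B)\ne0$. Here $|B|=q$ and $\sigma(B)\in H$, so that $|C|=n$ and $\sigma(C)=0$. Such a monomial exists, because
\[
\ord(f)\ge m(a-t+1)-\Big(ma-\frac q4\Big)=\frac q4-m(t-1)>0\,.\qedhere
\]
\end{proof}

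\medskip
We record some explicit consequences.

\begin{enumerate}
\item Let $q>q'>1$ be powers of the same prime, let $r,s\in\N$, and let $G=C_{q'}^{\,r}\oplus C_q^{\,s}$. Then $J(G)\le2$, and hence
\[
\frac1{16}\Big(s+\frac{rq'}q\Big)\le\log\frac{\mathsf s(G)}q\le50\Big(s+\frac{rq'}q\Big)\,.
\]
This covers the example in the Introduction.

\smallskip
\item If $G$ is a $p$-group of exponent $n>1$ and rank at most $p^j$, where $j\in\N$, then $J(G)\le j+2$. Thus, without any assumption on the invariant factors,
\[
\frac1{16}\cdot\frac{\mathsf D(G)}n\le\log\frac{\mathsf s(G)}n\le50(j+2)\,\frac{\mathsf D(G)}n\,.
\]

\smallskip
\item Let $G$, $J$, $k$ and $K$ be as in Proposition \ref{iterate}. Together with Lemma \ref{lower}.1, it shows that
\[
e^{K/8-1}k<\mathsf s_k(G)\le2\big(16e^{21K}\big)^Jk\,.
\]

\smallskip
\item The zero-sum subsequence in Theorem \ref{main} can be required to satisfy a polynomial side condition. Let $G$ be a $p$-group of exponent $n>1$, let $|X|\ge e^{25J(G)\kappa(G)}n$, and let $Q\colon\Z^X\to\F_p$ have degree less than $n/4$, with $Q(0)\ne0$. Then every sequence $(g_x)_{x\in X}$ over $G$ admits a set $B\subset X$ with $|B|=n$, $\sigma(B)=0$ and $Q(\mathbf 1_B)\ne0$. Indeed, if $f$ is the polynomial provided by \eqref{strong}, then $Q*f$ has positive order and a non-zero constant term.
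\end{enumerate}

\bigskip
\section{Concluding remarks and open problems}\label{4}
\bigskip

Theorem \ref{main} falls short of determining the order of $\log(\mathsf s(G)/n)$ for all $p$-groups, since we have not been able to remove the factor $J(G)$. In the proof of Proposition \ref{iterate}, the losses in the order of vanishing have a sum which is bounded independently of the number of steps. The length of the sequence, however, is multiplied by an extra factor in every step, even if the cyclic groups treated in that step contribute very little to $\kappa(G)$. The open cases are thus the groups in which $\kappa(G)$ is spread over an unbounded number of distinct invariant factors. We expect that neither $J(G)$ nor the parameter $m$ of Theorem \ref{general} is needed.

\medskip
\begin{conj}\label{4.1}
There is an absolute constant $c$ such that
\[
\mathsf s(G)\le e^{c\,\kappa(G)}\exp(G)
\]
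for every non-trivial finite abelian group $G$.
\end{conj}

\smallskip
By Lemma \ref{lower}.2, this would be best possible for every group, up to the value of $c$. We made no attempt to optimize the constants $1/16$ and $25$. In particular, our method gives neither exact values of $\mathsf s(G)$ nor the precise exponential growth rate of $\mathsf s(C_p^r)$, and it does not decide the conjecture of \cite{FGZ} which expresses $\mathsf s(C_n^r)$, for odd $n$, in terms of caps in $\F_3^r$.

\bigskip

\end{document}
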